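\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\q}{{\mathfrak q}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title{Universal sets of primes and $p$-group actions on number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A link in $S^3$ is universal if every closed oriented $3$-manifold is a
covering of $S^3$ branched over it. We prove an arithmetic counterpart of
the existence of such links: for every prime $p$ there is a finite set of
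primes $S$ such that every finite $p$-group is the Galois group of the
$p$-class field tower of a number field unramified outside $S.$
One can take $S=\{2,7\}$ for $p=2$ and $S=\{23\}$ for $p=23.$
This strengthens a theorem of Ozaki, in which the ramified primes depend on
the group. We also show that the fields unramified outside $S$ carry actions
of all finite $p$-groups with prescribed ramification and prescribed
$p$-class groups.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and statement of the main results}

In arithmetic topology a number field $K$ plays the role of a closed oriented
$3$-manifold, $\Q$ that of $S^3,$ and primes that of knots,
\cite{Morishita, Sikora}. Fix a prime $p.$ The $p$-part $Cl_p(K)$ of the class
group corresponds to the $p$-primary torsion of the first homology group.
The Galois group $\Pi_p(K)$ of the maximal unramified $p$-extension of $K$
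(its $p$-class field tower) corresponds to the pro-$p$ completion of the
fundamental group.

Sikora tested this dictionary on actions of the cyclic group $C_p,$
\cite{Sikora}. He bounded the number of ramified primes, or of branch circles,
in terms of the induced action on these invariants and on the units, and he
found almost the same inequalities in both subjects. Morin later gave them a
common proof, \cite{Morin}. In this paper we ask the complementary question of
what can be realized, when the branching set in the base is fixed once and for
all. Compare the following two problems.
\medskip

{\bf Problem T:} {\em Find a link in $S^3$ such that every closed, connected,
oriented $3$-manifold is a covering of $S^3$ branched over this link.}
\medskip

Such links are called universal. Thurston proved that they exist,
\cite{Thurston}, and Hilden, Lozano and Montesinos showed that the Borromean
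rings and the figure-eight knot are universal, \cite{HLM1, HLM2}.
No finite set of primes accommodates all number fields, but one can ask it to
accommodate their fundamental groups.
\medskip

{\bf Problem N:} {\em Find a finite set $S$ of rational primes such that every
finite $p$-group is isomorphic to $\Pi_p(K)$ for some number field $K$
unramified outside $S.$}
\medskip

We call such a set {\em $p$-universal.} (Ramification at infinity is always
allowed.)

\begin{theorem}\label{main}
For every prime $p$ there is a finite $p$-universal set. More precisely, the
following sets $S$ are $p$-universal:
\begin{enumerate}
\item for $p=2,$ the set $\{2,7\};$
\item for any odd $p,$ the set of prime divisors of $p(4p-1)q,$ for infinitely
many primes $q;$
\item for $p=3,$ the set $\{2,3,5\};$
\item for $p=23,$ the set $\{23\}.$
\end{enumerate}
In each case every finite $p$-group is realized by infinitely many fields.
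\end{theorem}

For instance, every finite abelian $2$-group is the $2$-class group of a field
of discriminant $\pm 2^a7^b.$ Part (4) shows that there are also counterparts
of universal knots.

Theorem \ref{main} is the case $s=0$ of the following result on group actions.
For the rest of this section, $S$ is any of the sets listed above.

\begin{theorem}\label{actions}
Let $\Gamma$ be a finite $p$-group and let $s\geq 0.$ For $i=1,\dots,s$ let
$1\ne I_i\triangleleft D_i\subset \Gamma$ be subgroups with $D_i/I_i$ cyclic.
Then there is a number field $M,$ unramified outside $S,$ with a faithful
action of $\Gamma$ such that
\begin{enumerate}
\item the class number of $M$ is prime to $p;$
\item exactly $s$ primes of $K=M^\Gamma$ ramify in $M,$ and their pairs of
inertia and decomposition groups are, up to conjugation,
$(I_1,D_1),\dots,(I_s,D_s).$
\end{enumerate}
Moreover, there is a $\Z_p$-extension each of whose layers can serve as $K.$
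\end{theorem}

\begin{corollary}\label{modules}
Let $G$ be a finite $p$-group.

(1) Let $A$ be a finite $\Z_p[G]$-module and let $(I_i,D_i)$ be pairs of
subgroups of $G$ as above. Then $G$ acts faithfully on a number field $L,$
unramified outside $S,$ so that $Cl_p(L)\simeq A$ as $G$-modules and the
ramification of $L/L^G$ is given by these pairs.

(2) Let $G$ act faithfully, by orientation preserving diffeomorphisms, on a
closed, connected, oriented $3$-manifold $Y.$ Assume that the points with
non-trivial stabilizer form a link. Then $G$ acts faithfully on a number field
$L,$ unramified outside $S,$ so that $Cl_p(L)$ is $G$-isomorphic to the
$p$-primary torsion of $H_1(Y,\Z),$ and the primes of $L$ ramified over $L^G$
correspond to the components of this link by a $G$-equivariant bijection
preserving inertia groups.
\end{corollary}

\begin{proof}
(1) Apply Theorem \ref{actions} to $\Gamma=A\rtimes G$ and put $L=M^A.$
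The inertia groups meet $A$ trivially, so $M/L$ is unramified.
Since $Cl_p(M)=0,$ it is the maximal unramified abelian $p$-extension of $L,$
and the Artin map identifies $Cl_p(L)$ with $A.$

(2) Let $I$ and $D$ be the pointwise and setwise stabilizers of a component.
The fixed set of every $g\ne 1$ is a union of components. Hence $I\ne 1,$ and
$D/I$ acts freely on a circle and is cyclic. Now use (1).
\end{proof}

For $G=C_p$ the corollary says that every module occurs together with every
number of ramified primes. Thus neither the unit term in the upper bound
\cite[Thm. 1.1(2)]{Sikora} nor the hypothesis on $Cl(L^G)$ in the lower bound
\cite[Thm. 1.3(2)]{Sikora} can be dropped, even for fields unramified outside
$S.$

If fields of infinite degree are allowed, then the restriction to $S$ loses no
groups at all.

\begin{theorem}\label{infinite}
Every countably based pro-$p$ group is isomorphic to $\Pi_p(K)$ for some
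algebraic extension $K$ of $\Q$ unramified outside $S.$
\end{theorem}

Without the restriction on ramification, Yahagi realized all finite abelian
$p$-groups as $p$-class groups, \cite{Yahagi}, and Ozaki proved the statements
corresponding to Theorems \ref{main} and \ref{infinite}, \cite{Ozaki}.
Hajir, Maire and Ramakrishna gave a shorter proof, in which $O(\log|\Gamma|)$
tame primes, depending on the group $\Gamma,$ are ramified, \cite{HMR}.
There are refinements concerning splitting conditions, \cite{MS}, and the degree
of the field, \cite{Kim}. For fixed ramification, it is known that a field
ramified only at $p$ can have an infinite $p$-class field tower, \cite{HMR2},
but this does not determine the group. As far as we know, Theorem \ref{main} is
new even in the weaker form which prescribes only $Cl_p(K).$

The outline of our proof is Ozaki's: one climbs through central extensions of
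order $p$ and absorbs their ramification by changing the base field.
In \cite{Ozaki} and \cite{HMR} these steps consume new primes, supplied by
Chebotarev's theorem. We have no new primes to use. Instead we work over a
$\Z_p$-extension, where the characters of order $p$ unramified outside $p$ form
an infinite vector space. The main point (Proposition \ref{generic}) is that the
characters which would create a non-trivial class group lie in finitely many
affine subspaces of infinite codimension. This follows from a connectivity
property of the primes above $p,$ which passes to cyclic extensions by a fixed
point argument. The sets $S$ come from the fields in which we can verify this
property to begin with. They are constructed in Section \ref{s_examples}.

Our results concern only $p$-parts, and $S$ depends on $p.$ We do not know
whether $\{p\}$ is $p$-universal for every $p.$

\section{Characters and ramification}

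\subsection{Notation}
All fields are algebraic over $\Q.$ Those whose characters we consider are
totally imaginary, so infinite primes play no role. A $p$-extension is a Galois
extension with pro-$p$ Galois group.

A {\em character} of a field $F$ is a continuous homomorphism $\chi$ from its
absolute Galois group $G_F$ to $\F_p.$ The fixed field of its kernel is
$F(\chi).$ We say that $F$ is {\em simply connected} if it has no non-zero
everywhere unramified character, that is, if $\Pi_p(F)=1.$ For a number field
this means $Cl_p(F)=0.$

For a prime $w$ of $F,$ let $I_w\subset G_w\subset G_F$ be its inertia and
decomposition groups. Put $H_w=\Hom(G_w,\F_p)$ and let $R_w$ be the image of
$H_w$ in $\Hom(I_w,\F_p).$ The kernel of $H_w\to R_w$ has dimension at most one.
A character $\chi$ has components $\chi_w\in H_w$ and $\bar\chi_w\in R_w.$
It is {\em split} at $w$ if $\chi_w=0,$ and it is unramified at $w$ if
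$\bar\chi_w=0.$

Let $H(F)$ be the space of characters of $F$ unramified outside $p.$
If $F$ has finitely many primes above $p,$ we put
$$R(F)=\bigoplus_{w|p}R_w,\qquad Q(F)=\operatorname{Coker}\bigl(H(F)\to
R(F)\bigr).$$

\subsection{Simply connected fields}
The first lemma is classical genus theory; compare \cite[\S 2.2]{HMR}.

\begin{lemma}\label{genus}
Let $F$ be simply connected, let $\chi\ne 0$ be a character of $F,$ and let $W$
be the set of primes at which $\chi$ ramifies. If $F(\chi)$ is not simply
connected, then there are a non-constant function $c:W\to\F_p$ and a character
$\psi$ of $F,$ unramified outside $W,$ such that
$\bar\psi_w=c(w)\bar\chi_w$ for all $w\in W.$
\end{lemma}

\begin{proof}
The group $\Gal(F(\chi)/F)=C_p$ fixes a non-zero unramified character of
$F(\chi).$ This character defines a Galois extension $F''/F$ of degree $p^2.$
Its inertia groups have order at most $p,$ and they generate $\Gal(F''/F)$
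because $F$ is simply connected. Hence $\Gal(F''/F)=C_p\times C_p.$
Let $\psi$ be a character of this group independent of $\chi.$ It vanishes on
every $I_w\cap\ker\chi,$ so $\bar\psi_w$ is a multiple $c(w)\bar\chi_w$ of
$\bar\chi_w.$ If $c$ were constant on $W,$ then $\psi-c\chi$ would be a non-zero
unramified character of $F.$
\end{proof}

\begin{lemma}\label{union}
Let $F_0\subset F_1\subset\dots$ be simply connected fields, unramified over
$F_0$ outside $p.$ Then their union is simply connected.
\end{lemma}

\begin{proof}
An unramified character of the union is the restriction of some
$\chi\in H(F_n).$ The union $\mathcal I$ of all inertia groups above $p$ in
$G_\Q$ is compact. For $m\geq n$ the compact sets
$\{g\in {\mathcal I}\cap G_{F_m}:\chi(g)\ne 0\}$ decrease and have empty
intersection, so one of them is empty. Thus $\chi$ becomes unramified, and hence
zero, over some $F_m.$
\end{proof}

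\subsection{Duality in $\Z_p$-extensions}\label{ss_duality}
This subsection is needed only in Section \ref{s_examples}.
Let $F=\bigcup F_j$ be a $\Z_p$-extension of a number field $F_0.$
Let $\Sigma=\Sigma_1\sqcup\Sigma_2$ be a finite set of primes of $F_0$ which
contains the primes above $p,$ and assume that $F$ has only finitely many primes
above $\Sigma.$ Denote by $G_\Sigma(\cdot)$ the Galois group of the maximal
extension unramified outside $\Sigma.$

Let $V_j\subset F_j^*/F_j^{*p}$ be the group of classes which have valuation
divisible by $p$ at all primes outside $\Sigma$ and are local $p$-th powers at
all primes above $\Sigma_2.$ This is the kernel of the localization of
$H^1(G_\Sigma(F_j),\mu_p)$ at $\Sigma_2.$ Therefore the Poitou--Tate sequence,
\cite[(8.6.10)]{NSW}, gives an exact sequence
\begin{equation}\label{PT}
\begin{split}
H^1(G_\Sigma(F_j),\F_p)\to\bigoplus_{w|\Sigma_1}H_w\to V_j^\vee
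&\to H^2(G_\Sigma(F_j),\F_p)\\
&\to\bigoplus_{w|\Sigma}H^2(G_w,\F_p).
\end{split}
\end{equation}
Restriction from $F_j$ to $F_{j+1}$ acts on the middle term as the dual of the
norm. The following consequence is of the same kind as the arithmetic Riemann
existence theorems, cf. \cite[Ch. X \S 5]{NSW}, \cite{Wingberg}.

\begin{lemma}\label{local}
Assume that the norm $V_{j+1}\to V_j$ is trivial for all large $j.$
Let $K$ be a finite extension of $F$ contained in a $p$-extension of $F$
unramified outside $\Sigma.$ Then $H^2(G_\Sigma(K),\F_p)=0,$ and the map
$$H^1(G_\Sigma(K),\F_p)\to\bigoplus_{w|\Sigma_1}H_w$$
is onto, the sum being over primes of $K.$
\end{lemma}

\begin{proof}
Take the direct limit of (\ref{PT}). The middle term vanishes by assumption.
The last term vanishes because the local degrees are divisible by $p^\infty.$
This proves the lemma for $K=F.$

Let $X$ be a finite $G_\Sigma(F)$-module whose composition factors are all the
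trivial module $\F_p.$ By induction on the length, $H^2(G_\Sigma(F),X)=0.$
We claim that $H^1(G_\Sigma(F),X)$ maps onto
$\bigoplus_{w|\Sigma_1}H^1(G_w,X).$ Write $0\to X'\to X\to X''\to 0$ with
shorter $X'$ and $X''.$ The image in $X''$ of a family of local classes comes from
a global class, and this class lifts to $X$ since $H^2(G_\Sigma(F),X')=0.$
After subtracting the lift we are left with a family coming from $X',$ which is
global by induction. Now take $X$ to be coinduced from the trivial
$G_\Sigma(K)$-module $\F_p$ and apply Shapiro's lemma.
\end{proof}

\section{Cyclic group actions on simply connected fields}\label{s_cyclic}

\subsection{Connectivity}
Let $F$ be a field with finitely many primes above $p,$ and let $W$ be a set of
such primes. For a function $c:W\to\F_p$ and for $\eta\in H(F)$ let
$$m_c(\eta)\in Q(F)$$
be the class of the element of $R(F)$ with components $c(w)\bar\eta_w$ for
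$w\in W$ and $0$ for $w\notin W.$ It vanishes exactly when this rescaled
ramification of $\eta$ is again the ramification of a character.

Let $A\subset H(F)$ be a subspace whose elements are unramified outside $W.$
Then $m_c(A)=0$ for constant $c.$ We say that $A$ {\em connects} $W$ if $m_c(A)$
is infinite for every non-constant $c.$

\begin{lemma}\label{inherit}
Assume that $A$ connects $W.$ Let $F'=F(\chi),$ where $0\ne\chi\in H(F).$
Assume that $F'$ is simply connected and that $\chi$ is not split at some prime
of $W.$ Then the image $A'$ of $A$ in $H(F')$ connects the set $W'$ of primes of
$F'$ above $W.$
\end{lemma}

\begin{proof}
Let $\tau$ generate $\Gal(F'/F)=C_p.$ We show first that the restriction
$Q(F)\to Q(F')$ has finite kernel. Let $Y$ be the space of those $r\in R(F)$
whose image in $R(F')$ is the ramification of a character $\psi_r\in H(F').$
Since $F'$ is simply connected, $\psi_r$ is unique. Hence it is linear in $r$
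and fixed by $\tau.$ The cokernel of $H(F)\to H(F')^{C_p}$ embeds into
$H^2(C_p,\F_p)=\F_p.$ Thus for $r$ in a subspace of finite index of $Y,$ the
character $\psi_r$ is the restriction of some $\psi\in H(F).$ For such $r$ the
difference $r-\bar\psi$ lies in the kernel of $R(F)\to R(F').$ This kernel is
finite, because the inertia groups of $F'$ have index at most $p$ in those of
$F.$ So the image of $Y$ in $Q(F)$ is finite, as claimed.

Now let $Z$ be the space of functions $c:W'\to\F_p$ for which $m_c(A')$ is
finite. It contains the constants. It is stable under $\tau,$ since $\tau$ fixes
the elements of $A'.$ Suppose that $Z$ contains a non-constant function.
Then $\tau$ has a non-zero fixed vector in $Z$ modulo constants, so there is a
non-constant $c\in Z$ with $\tau c-c$ constant. By assumption $\tau$ fixes a
point of $W',$ and hence this constant is zero. Therefore $c$ is the pull-back
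of a non-constant function $c_0$ on $W,$ and $m_c(A')$ is the image of the
infinite space $m_{c_0}(A)$ under $Q(F)\to Q(F').$ This contradicts the
finiteness of the kernel.
\end{proof}

\subsection{Bases}\label{ss_bases}
Let $E$ be a $\Z_p$-extension of a totally imaginary number field $E_0.$
Let $U$ be the set of primes of $E$ above $p,$ and let $\Omega$ be the maximal
$p$-extension of $E$ unramified outside $p.$ For $u\in U$ put
$$A_u=\{\eta\in H(E):\eta_u=0\}.$$
We call $E$ a {\em base} if $U$ is finite, $|U|\geq 3,$ and the following
conditions hold.

\begin{enumerate}
\item[(B1)] $E$ is simply connected.
\item[(B2)] For every finite extension $K$ of $E$ in $\Omega$:
\begin{enumerate}
\item[(a)] if $\widetilde P\to P$ is a surjection of finite $p$-groups with
kernel of order $p,$ then every homomorphism $G_K\to P$ unramified outside $p$
lifts to a homomorphism $G_K\to\widetilde P$ unramified outside $p;$
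\item[(b)] for every $u\in U,$ the map $H(K)\to\bigoplus_{w|u}H_w$ is onto.
\end{enumerate}
\item[(B3)] For every $u\in U,$ the space $A_u$ connects $U\setminus\{u\}.$
\end{enumerate}

In Section \ref{s_examples} we construct, for each set $S$ of Theorem
\ref{main}, a base which is unramified over $\Q$ outside $S.$ Until then $E$ is
a fixed base.

\subsection{Generic characters}
Call a field $L$ {\em admissible} if there is a chain
$$E=L_0\subset L_1\subset\dots\subset L_n=L,\qquad L_{i+1}=L_i(\chi_i),\quad
\chi_i\in H(L_i),$$
in which every $L_i$ is simply connected and every $\chi_i$ ramifies at primes
above at least two different elements of $U.$ Such fields are contained in
$\Omega.$

\begin{proposition}\label{generic}
Let $L$ be admissible, let $u\in U,$ and let $\psi\in H(L)$ be unramified at all
primes above $u.$ Then there is $\eta\in A_u$ such that the character
$\chi=\psi+\eta|_L$ ramifies at all primes above $U\setminus\{u\}$ and $L(\chi)$
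is admissible.
\end{proposition}

\begin{proof}
Let $W$ be the set of primes of $L$ above $U\setminus\{u\}.$ Each $\chi_i$ in the
chain defining $L$ ramifies at some prime above $U\setminus\{u\}.$ Hence, by (B3)
and Lemma \ref{inherit}, the image of $A_u$ in $H(L)$ connects $W.$

Let $N$ be the number of non-constant functions $c:W\to\F_p.$ Choose a finite
subspace $A\subset A_u$ on which each of the corresponding linear maps
$\eta\mapsto m_c(\eta|_L)$ takes more than $N$ values. For a given $c,$ the
proportion of $\eta\in A$ with $m_c(\eta|_L)=-m_c(\psi)$ is less than $1/N.$
Hence we can choose $\eta\in A$ so that
\begin{equation}\label{nonzero}
m_c(\chi)\ne 0\quad\text{for all non-constant $c.$}
\end{equation}
Since $|W|\geq 2,$ this applies to the characteristic function of each $w\in W.$
It follows that $\chi$ ramifies exactly at $W.$ By (\ref{nonzero}) and Lemma
\ref{genus}, $L(\chi)$ is simply connected.
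\end{proof}

\section{$p$-group actions on number fields}\label{s_actions}

In this section we deduce Theorems \ref{actions} and \ref{infinite} from the
existence of a base $E$ unramified over $\Q$ outside $S.$ All the fields which we
construct lie in $\Omega,$ so they are unramified outside $S$ as well.

\subsection{Two operations on covers}
A {\em cover} with group $P$ is a pair $(K,\rho),$ where $K$ is a finite
extension of $E$ in $\Omega$ and $\rho:G_K\to P$ is a surjection onto a finite
$p$-group, such that the fixed field $L$ of $\ker\rho$ is admissible.
It is {\em split above} $u\in U$ if $\rho(G_w)=1$ for all primes $w|u$ of $K.$
The trivial cover $(E,1)$ is split above every $u.$

The first operation enlarges the group.

\begin{lemma}\label{lift}
Let $(K,\rho)$ be a cover with group $P$ which is split above $u.$
Let $\widetilde P\to P$ be a surjection with kernel $Z$ of order $p.$
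Then $\rho$ lifts to a cover $(K,\tilde\rho)$ with group $\widetilde P$ which is
split above $u$ and satisfies $Z\subset\tilde\rho(I_w)$ for all $w$ above
$U\setminus\{u\}.$
\end{lemma}

\begin{proof}
Identify the central subgroup $Z$ with $\F_p.$ By (B2)(a), $\rho$ has a lift
$\rho_1$ unramified outside $p.$ For $w|u$ the restriction of $\rho_1$ to $G_w$
is an element of $H_w.$ By (B2)(b) we can twist $\rho_1$ by an element of $H(K)$
so that all these restrictions become trivial. Apply Proposition \ref{generic}
to $\psi=\rho_1|_{G_L}\in H(L),$ and let $\tilde\rho$ be the twist of $\rho_1$ by
$\eta|_K.$ The restriction of $\tilde\rho$ to $G_L$ is $\chi\ne 0.$
Hence $\tilde\rho$ is onto and the fixed field of its kernel is $L(\chi).$
The local assertions hold because $\eta_u=0$ and $\chi$ ramifies at all primes
above $U\setminus\{u\}.$
\end{proof}

The second operation changes the local groups above one element of $U$ and
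leaves the others as they were.

\begin{lemma}\label{change}
Let $(K,\rho)$ be a cover and let $u\in U.$ For every prime $w|u$ of $K$ let
$\lambda_w\in H_w$ vanish on $I_w\cap\ker\rho.$ Then there is $\chi\in H(K)$ with
$\chi_w=\lambda_w$ for all $w|u,$ such that
\begin{enumerate}
\item $K'=K(\chi)$ has degree $p$ over $K,$ and $(K',\rho|_{G_{K'}})$ is a cover
with the same group;
\item every prime $w$ of $K$ above $U\setminus\{u\}$ has a unique extension $w'$
to $K',$ and $\rho(I_{w'})=\rho(I_w),$ $\rho(G_{w'})=\rho(G_w).$
\end{enumerate}
\end{lemma}

\begin{proof}
By (B2)(b) there is $\chi_0\in H(K)$ with the prescribed components.
Its restriction $\psi$ to $L$ is unramified above $u.$ Take $\eta$ as in
Proposition \ref{generic} and put $\chi=\chi_0+\eta|_K.$ Then $\chi|_L\ne 0$ and
$LK'$ is admissible, which gives (1). For $w$ as in (2), the character $\chi$ is
non-zero on $I_w\cap\ker\rho.$ Hence $w$ ramifies in $K',$ and intersecting $I_w$
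or $G_w$ with $\ker\chi$ does not change its image under $\rho.$
\end{proof}

\begin{corollary}\label{absorb}
Finitely many applications of Lemma \ref{change} at $u$ make a given cover split
above $u.$
\end{corollary}

\begin{proof}
If $\rho(G_w)\ne 1,$ let $\lambda_w$ be the composition of $\rho$ with a non-zero
character of $\rho(G_w).$ Otherwise let $\lambda_w=0.$ This decreases all the
non-trivial groups $\rho(G_w)$ above $u.$ Now repeat.
\end{proof}

\subsection{Proofs of the theorems}\

{\bf Proof of Theorem \ref{infinite}:}
Write the given group as the inverse limit of a finite or infinite sequence
$1=P_0\leftarrow P_1\leftarrow\dots$ of surjections with kernels of order $p.$
Suppose that $(K_i,\rho_i)$ is a cover with group $P_i$ which is split above all
of $U.$ Apply Lemma \ref{lift}, and then Corollary \ref{absorb} at each element
of $U$ in turn. By Lemma \ref{change}(2), the result is a cover
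$(K_{i+1},\rho_{i+1})$ with group $P_{i+1}$ which is again split above all of $U.$
Here $K_i\subset K_{i+1}$ and $\rho_{i+1}$ lifts the restriction of $\rho_i.$

Start with the trivial cover, and let $K$ and $L$ be the unions of the fields
$K_i$ and of the corresponding admissible fields. Each $\rho_i$ remains onto on
$G_K,$ so $L/K$ is an unramified extension with group $\varprojlim P_i.$
By Lemma \ref{union}, $L$ is simply connected. Hence
$\Pi_p(K)=\varprojlim P_i.$ \qed
\medskip

{\bf Proof of Theorem \ref{actions}:}
We first construct the required extension over a finite extension of $E.$
Some $u_1\in U$ ramifies in the $\Z_p$-extension $E/E_0,$ and so its residue
field is finite. Choose $u_0\in U$ different from $u_1.$

Apply Lemma \ref{lift} with $u=u_0$ along a central series of $\Gamma.$
We obtain a cover $(E,\rho)$ with group $\Gamma$ such that
$\rho(I_{u_1})=\Gamma.$ By Corollary \ref{absorb}, make it split above
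$U\setminus\{u_1\}.$ Then apply Lemma \ref{change} at $u_1$ several times, with
all $\lambda_w=0.$ This gives a cover $(K,\rho),$ split above
$U\setminus\{u_1\},$ with at least $s$ primes $w$ above $u_1.$ Each of them has a
finite residue field and satisfies $\rho(I_w)=\Gamma.$ Assign the pairs
$(I_i,D_i)$ to $s$ of these primes and the pair $(1,1)$ to the remaining ones.

Consider such a prime $w$ with its pair $(I,D),$ and let $g\in D$ generate $D/I.$
Let $d:G_w\to\Z_p$ be given by the unramified $\Z_p$-extension. The map
$(\rho,d):G_w\to\Gamma\times\Z_p$ is onto, and it maps $I_w$ onto
$\Gamma\times 0.$ The subgroup
$$J=\{(\gamma,\,|I|\cdot n):\ n\in\Z_p,\ \gamma\in g^nI\}$$
has index $|I|\cdot[\Gamma:I]=|\Gamma|.$ It meets $\Gamma\times 0$ in $I,$ and its
projection to $\Gamma$ is $D.$ Write $|\Gamma|=p^a$ and choose a chain
$\Gamma\times\Z_p=J_0\supset J_1\supset\dots\supset J_a=J$ in which each term is
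normal of index $p$ in the preceding one. The length $a$ is the same for all $w.$

Apply Lemma \ref{change} at $u_1$ exactly $a$ times. In the $i$-th step let
$\lambda_w$ be the character whose kernel is the preimage of $J_i.$
This is allowed, because $(\rho,d)$ vanishes on $I_w\cap\ker\rho.$
No prime above $u_1$ splits in these steps, and at the end the inertia and
decomposition groups at $w$ are $I$ and $D.$ We have obtained a finite extension
$K$ of $E$ and a simply connected $\Gamma$-extension $M$ of $K$ in $\Omega$ with
the required ramification.

It remains to descend to number fields. Choose a $\Gamma$-extension of number
fields $M_0/K_0$ with $E_0\subset K_0,$ $K=K_0E$ and $M=M_0E.$ Let $K_j$ be the
layers of the $\Z_p$-extension $K/K_0,$ and put $M_j=M_0K_j.$ The extensions
$M_j/K_j$ are unramified outside $p.$ For large $j$ the primes of $K_j$ above $p$
correspond bijectively to those of $K.$ Their inertia and decomposition groups in
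$\Gamma$ decrease with $j,$ and by compactness they are eventually those of $M/K.$
Finally, for large $j$ some prime of $M_j$ is totally ramified in $M.$ A non-zero
unramified character of $M_j$ would therefore remain non-zero over $M.$
Hence $Cl_p(M_j)=0.$ \qed

\section{Examples}\label{s_examples}

We complete the proofs by constructing a base for each set listed in Theorem
\ref{main}.

\subsection{Bases over imaginary quadratic fields}
Let $k$ be an imaginary quadratic field with class number $h$ prime to $p,$ in
which $p=v\bar v$ splits. Let $\pi$ generate a power of $v$ with exponent prime
to $p.$ By class field theory, the Galois group of the maximal abelian
$p$-extension of $k$ unramified outside $v$ is the pro-$p$ part of $\Z_p^*$
modulo the roots of unity of $k.$ Thus this extension is a $\Z_p$-extension
$k_\infty=\bigcup k_j,$ totally ramified at $v.$ Every other prime $\p$ of $k$
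also has finitely many primes above it in $k_\infty,$ because a generator of
$\p^h$ has infinite order in $\Z_p^*.$

\begin{proposition}\label{criterion}
Let $\q\nmid p$ be a prime of $k,$ and let $\alpha$ and $\beta$ be characters of
$k_\infty$ unramified outside $p\q.$ Assume that
\begin{enumerate}
\item every non-zero element of $H(k)$ is non-split both at $v$ and at $\bar v;$
\item $\alpha$ is split at $\bar v$ and not at $v,$ $\beta$ is split at $v$ and
not at $\bar v,$ and both ramify at all primes above $\q;$
\item $E=k_\infty(\alpha,\beta)$ is simply connected.
\end{enumerate}
Then $E$ is a base.
\end{proposition}

\begin{proof}
By (1), the decomposition groups of $v$ and of $\bar v$ in the maximal
$p$-extension of $k$ unramified outside $p$ are the whole Galois group.
Hence $v$ and $\bar v$ extend uniquely to $k_\infty,$ as is implicit in (2), and
\begin{equation}\label{nonsplit}
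\text{no non-zero element of $H(k_j),$ $j\leq\infty,$ is split at $v$ or at
$\bar v.$}
\end{equation}
By (2), $E$ has $p$ primes above $v$ and $p$ primes above $\bar v.$
So $|U|=2p.$ Condition (B1) is (3).

{\em Proof of (B2).} Use Section \ref{ss_duality} with $F=k_\infty,$
$\Sigma=\{v,\bar v,\q\},$ and $\Sigma_2=\{v\}$ or $\{\bar v\}.$
Let $V_j^0\subset V_j$ consist of the classes whose valuations above $\q$ are also
divisible by $p.$ We claim that $V_j^0$ is trivial. For $p=2$ this is
(\ref{nonsplit}), by Kummer theory.

Let $p$ be odd. Then neither $k_j$ nor its completions above $p$ contain $\mu_p.$
By the inflation-restriction sequence, the invariants of the $p$-group
$\Gal(k_j/k)$ in $V_j^0$ come from $V_0^0.$ So we may assume that $j=0.$
Since $p\nmid h,$ the elements of $V_0^0$ have the form $\pi^a\bar\pi^b.$
At $v,$ the valuation of $\pi$ is prime to $p,$ and $\bar\pi$ is a unit which is
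not a $p$-th power, since $\bar v$ is inert in $k_\infty.$ The situation at
$\bar v$ is conjugate. Hence $p$ divides $a$ and $b,$ which proves the claim.

For large $j$ the primes above $\q$ are inert in $k_{j+1}/k_j,$ so the norm maps
$V_{j+1}$ into $V_j^0.$ Thus Lemma \ref{local} applies with $\Sigma_1=\{v,\q\}$
and with $\Sigma_1=\{\bar v,\q\}.$ Prescribing zero components above $\q,$ we get
(B2)(b).

Let $\rho:G_K\to P$ be as in (B2)(a). The obstruction to lifting it lies in
$H^2(G_\Sigma(K),\F_p)=0,$ so it has a lift unramified outside $\Sigma.$
The residue field of a prime $w|\q$ of $K$ has no non-trivial $p$-extension.
Hence $\rho(G_w)=1,$ and the restriction of the lift to $G_w$ is an element of
$H_w.$ By Lemma \ref{local}, a twist removes all these restrictions.

{\em Proof of (B3).} Let $u|\bar v,$ and put $B=k_\infty(\alpha).$ This field has
one prime above $v,$ which we still denote by $v,$ and $p$ primes above $\bar v.$
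The latter do not split in $E=B(\beta).$ Tame inertia groups are cyclic, so
$\beta|_B\in H(B).$ Let $u'$ be the prime of $B$ below $u,$ let $W$ be the set of
the other primes of $B$ above $p,$ and let
$A=\{\eta\in H(B):\eta_{u'}=0\}.$ By Lemma \ref{inherit} it is enough to show that
$A$ connects $W.$

Let $X$ be the space of elements of $H(B)$ unramified at $v.$ We claim that $X$ is
finite. It suffices to show that its invariants under $\Gal(B/k_\infty)=C_p$ are
finite. A subspace of finite index of these invariants consists of restrictions of
characters $\phi$ of $k_\infty$ unramified outside $p\q.$ At $v$ and above $\q$
such a character becomes unramified over $B,$ so there are finitely many
possibilities for its components there. By (\ref{nonsplit}), these components
determine $\phi.$ This proves the claim.

Let $c:W\to\F_p$ be non-constant. Subtracting a constant, we may assume that
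$c(v)=0.$ Then $c(t)\ne 0$ for some $t\in W$ above $\bar v.$ If $\eta\in A$ and
$m_c(\eta)=0,$ then $c(t)\bar\eta_t=\bar\psi_t$ for some $\psi\in X.$
So the kernel of $m_c$ on $A$ has finite image in $R_t.$ On the other hand, $A$
maps onto $R_t$ by Lemma \ref{local}, and $R_t$ is infinite by local class field
theory. Hence $m_c(A)$ is infinite.

For $u|v$ the proof is the same, with $B=k_\infty(\beta)$ and with $v$ and
$\bar v$ interchanged.
\end{proof}

\subsection{Odd primes}
For odd $p$ the hypotheses can be expressed by linking numbers.
Let $\p_1=v,$ $\p_2=\bar v,$ and let $\p_3=\q$ be a prime of $k$ whose norm is
$1$ mod $p.$ Up to a scalar, there is a unique non-zero character $\theta_i$ of
$k$ unramified outside $\p_i.$ For $i\ne j$ put
$$\ell_{ij}=\theta_j(\operatorname{Frob}_{\p_i})\in\F_p.$$

\begin{proposition}\label{linking}
Assume that
\begin{equation}\label{lk}
\ell_{12}\,\ell_{21}\,\ell_{13}\ne 0\qquad\text{and}\qquad
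\ell_{12}\,\ell_{23}\,\ell_{31}\ne\ell_{21}\,\ell_{32}\,\ell_{13}.
\end{equation}
Then $E=k_\infty(\theta_2,\theta_3)$ is a base. If $\ell_{12}\ell_{21}\ne 0,$ then
infinitely many primes $\q$ satisfy (\ref{lk}).
\end{proposition}

The condition $\ell_{12}\ne 0$ is the one in Gold's criterion, \cite{Gold}, and
the determinant argument below goes back to Fr\"ohlich, cf. \cite{Frohlich}.

\begin{proof}
We check the hypotheses of Proposition \ref{criterion}. The space $H(k)$ is
spanned by $\theta_1$ and $\theta_2,$ so (1) follows from
$\ell_{12}\ell_{21}\ne 0.$ The extension $k_\infty/k$ is totally ramified at $v,$
and at $\bar v$ it is the unramified $\Z_p$-extension. Hence the restrictions of
$$\alpha=\theta_3,\qquad\beta=\ell_{13}\theta_2-\ell_{12}\theta_3$$
satisfy (2).

To prove (3), let $M$ be the maximal unramified $p$-extension of $E$ and let
$\Delta=\Gal(M/k).$ Choose an inertia group in $\Delta$ for each $\p_i.$
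These three groups generate $\Delta,$ since $k$ is simply connected. They map
isomorphically onto the three factors of $\Gal(E/k)=\Z_p\times C_p\times C_p.$
Therefore $M=E$ as soon as $\Delta$ is abelian.

Let $x_i$ generate the $i$-th inertia group, with $\theta_i(x_i)=1,$ and let $y_i$
be a Frobenius element in the corresponding decomposition group. Then $y_i$
commutes with $x_i,$ because the inertia group embeds into the abelian group
$\Gal(E/k).$ Put $\Delta'=[\Delta,\Delta].$ The vector space
$\Delta'/\Delta'^p[\Delta',\Delta]$ is spanned by $a=[x_1,x_2],$ $b=[x_2,x_3]$ and
$c=[x_3,x_1].$ In it the relations $[x_i,y_i]=1$ become
$$\ell_{12}\,a=\ell_{13}\,c,\qquad\ell_{23}\,b=\ell_{21}\,a,\qquad
\ell_{31}\,c=\ell_{32}\,b.$$
By (\ref{lk}) the determinant of this system is non-zero. Hence $a=b=c=0$ and
$\Delta'=1.$

For the last assertion, note that $\pi$ is not a $p$-th power in $k(\mu_p).$
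The group $\Gal(k(\mu_p)/k)$ acts on its Kummer character by non-trivial scalars,
and it fixes $\theta_1$ and $\theta_2.$ So these three characters of $k(\mu_p)$
are independent. By Chebotarev's theorem there are infinitely many $\q$ which
split in $k(\mu_p),$ have $\ell_{31}=0$ and $\ell_{32}\ne 0,$ and modulo which
$\pi$ is not a $p$-th power. The last condition means that $\ell_{13}\ne 0,$ and
(\ref{lk}) follows.
\end{proof}

\begin{example}
Let $k=\Q(\sqrt{1-4p})$ and $\pi=(1+\sqrt{1-4p})/2.$ Then $\pi\bar\pi=p$ and
$\pi+\bar\pi=1,$ so $p$ splits and we can take $v=(\pi).$ The discriminant of $k$
is odd. A reduced form $(a,b,c)$ of this discriminant has $a<\sqrt{4p/3},$ and
there are $a$ odd values of $b$ in $(-a,a].$ Hence
$$h<2p/3+\sqrt{p/3}\leq p.$$
At $v$ the element $\bar\pi=1-\pi$ generates $1+p\Z_p.$ Thus $\ell_{21}\ne 0,$ and
by symmetry $\ell_{12}\ne 0.$ Proposition \ref{linking} gives the bases for
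Theorem \ref{main}(2).
\end{example}

\begin{example}
Let $p=3,$ $k=\Q(\sqrt{-2}),$ $\pi=1+\sqrt{-2}$ and $\q=(5).$ Here $h=1$ and $\q$
has norm $25.$ Take $\theta_2$ to be the conjugate of $\theta_1,$ so that
$\ell_{21}=\ell_{12}$ and $\ell_{32}=\ell_{31}.$ At $\bar v$ we have
$\pi\equiv 5$ mod $9.$ Since $5$ is not a cube mod $9,$ both $\ell_{12}$ and
$\ell_{31}$ are non-zero. Next, $\pi^8\equiv 2+\sqrt{-2}\not\equiv 1$ mod $5,$ so
$\ell_{13}\ne 0.$ Finally $\ell_{23}=-\ell_{13},$ because $\pi\bar\pi=3$ is a cube
mod $5.$ Hence (\ref{lk}) holds, and we have a base for Theorem \ref{main}(3).
\end{example}

\subsection{The set $\{2,7\}$}
Let $p=2,$ $k=\Q(\sqrt{-7}),$ $\pi=(1+\sqrt{-7})/2,$ $v=(\pi)$ and
$\q=(\sqrt{-7}).$ Here $h=1.$ We identify square classes with their Kummer
characters, and we check the hypotheses of Proposition \ref{criterion} for the
conjugate elements
$$\alpha=-\pi\sqrt{-7},\qquad\beta=\bar\pi\sqrt{-7}.$$
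In $k_v=\Q_2$ the element $\bar\pi$ is the odd root of $x^2-x+2.$ Hence
\begin{equation}\label{mod8}
\bar\pi\equiv 3,\qquad\sqrt{-7}=1-2\bar\pi\equiv 3\pmod 8\quad\text{at $v.$}
\end{equation}

(1) The space $H(k)$ is spanned by $-1,\pi,\bar\pi.$ These classes are independent
at $v$ by (\ref{mod8}), and at $\bar v$ by symmetry.

(2) By (\ref{mod8}), $\beta$ is a square at $v,$ and so $\alpha$ is a square at
$\bar v.$ Both ramify at $\q,$ and $\beta$ ramifies at $\bar v.$ This remains true
over $k_\infty.$ Since $-\pi\equiv 5$ mod $8$ at $\bar v,$ the first layer of
$k_\infty$ is $k(\sqrt{-\pi}).$ Neither $\alpha$ nor $\alpha/(-\pi)=\sqrt{-7}$ is
a square at $v,$ so $\alpha$ does not become split at $v$ over $k_\infty.$

(3) The extension $B_0=k(\sqrt\beta)$ ramifies exactly at $\bar v$ and $\q.$
No character of $k$ ramifies exactly at $\q,$ since $\F_7^*/\pm 1$ has odd order.
By Lemma \ref{genus}, $B_0$ has odd class number. Let $w_1$ and $w_2$ be its
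primes above $v.$ The element
$$\ve=1+2\sqrt{-7}+2\pi\sqrt\beta$$
is a unit, as its norm to $k$ is $(1+2\sqrt{-7})^2-8\pi\sqrt{-7}=1.$
By (\ref{mod8}), $\ve\equiv 1+6+4\equiv 3$ mod $8$ at $w_2.$ Thus $-1$ and $\ve$
generate the local units $\Z_2^*$ topologically, and by class field theory $B_0$
has no non-zero character unramified outside $w_2.$

Let $M$ be the maximal unramified $2$-extension of $E.$ The extension $E/B_0$ is
unramified at $\bar v$ and at $\q,$ so $M/B_0$ is a $2$-extension unramified
outside $\{w_1,w_2\}.$ By the above, no subgroup of index two of $\Gal(M/B_0)$
contains an inertia group of $w_1.$ Hence $w_1$ is totally ramified in $M,$ and
$M=E.$ This gives a base for Theorem \ref{main}(1).

The fields obtained from this base lie in $2$-extensions of $\Q.$ For such fields
two primes are necessary: the maximal $2$-extension of $\Q$ unramified outside a
single prime is totally ramified at that prime, so the number fields in it have
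odd class numbers.

\subsection{A universal prime}
Let $p=23,$ and let $N$ be the splitting field of $x^3-x-1.$ It is the Hilbert
class field of $\Q(\sqrt{-23}),$ its Galois group is $S_3,$ and it is ramified
only at $23.$ It has three primes $u_1,u_2,u_3$ above $23,$ each with completion
$\Q_{23}(\sqrt{-23}).$ Let $E=\bigcup N_j$ be the cyclotomic $\Z_p$-extension of
$N.$ The three primes are totally ramified in $E,$ and we keep their names.
The following proposition gives Theorem \ref{main}(4).

\begin{proposition}
$E$ is a base.
\end{proposition}

\begin{proof}
By symmetry it is enough to check (B2) and (B3) for $u=u_1.$ Let $\iota\in S_3$ be
the involution fixing $u_1,$ and let $\ve$ be the root of $x^3-x-1$ fixed by
$\iota.$ The fields $\Q(\sqrt{-23})$ and $\Q(\ve)$ have class numbers $3$ and $1.$
Every simple $\F_p[S_3]$-module has a non-zero vector fixed by $A_3$ or by
$\iota.$ Hence $Cl_p(N)=0.$

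For a local unit $y$ at $u_i$ define $\nu_i(y)\in\F_p$ by
$$\operatorname{Nm}(y)^{22}\equiv 1+23\,\nu_i(y)\pmod{23^2},$$
where $\operatorname{Nm}$ is the local norm to $\Q_{23}.$ At $u_1$ the root $\ve$
becomes an element $e\in\Z_{23}$ with $e\equiv 348$ mod $23^2,$ and
$348^{22}\equiv 1+12\cdot 23$ mod $23^2.$ The three local norms of $\ve$ are
$e^2,e^{-1},e^{-1}.$ Therefore
$$(\nu_1,\nu_2,\nu_3)(\ve)=12\cdot(2,-1,-1).$$
The unit rank of $N$ is two. Using the conjugates of $\ve,$ we see that
\begin{equation}\label{units}
\begin{array}{c}
\text{$(\nu_1,\nu_2,\nu_3)$ maps ${\mathcal O}_N^*/{\mathcal O}_N^{*p}$
isomorphically}\\
\text{onto the plane $z_1+z_2+z_3=0$ in $\F_p^3.$}
\end{array}
\end{equation}

{\em Proof of (B1).} By Chevalley's formula, \cite[Ch. 13, Lemma 4.1]{Lang}, the
number of ideal classes of $N_j$ fixed by $\Gal(N_j/N)$ is
$|Cl(N)|\cdot p^{2j}/n_j,$ where $n_j$ is the index in ${\mathcal O}_N^*$ of the
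units which are norms from $N_j.$ The three local norms of such a unit are
$p^j$-th powers in $\Z_p^*.$ Hence (\ref{units}) implies that $p^{2j}$ divides
$n_j.$ So $Cl_p(N_j)=0$ for all $j,$ and Lemma \ref{union} applies.

{\em Proof of (B2).} Use Section \ref{ss_duality} with $\Sigma_1=\{u_1\}$ and
$\Sigma_2=\{u_2,u_3\}.$ By Lemma \ref{local} it suffices to show that all $V_j$
are trivial. Neither $N_j$ nor its completions above $p$ contain $\mu_p,$ so, as
in the proof of Proposition \ref{criterion}, we may assume that $j=0.$
The involution $\iota$ acts on $V_0,$ and we treat its two eigenspaces separately.

Let $x\in V_0$ satisfy $\iota x=x^{-1}.$ Then its valuation at $u_1$ is divisible
by $p,$ so $x$ is the class of a unit. This unit has $\nu_2=\nu_3=0,$ and $x=1$ by
(\ref{units}).

Let $x\in V_0$ satisfy $\iota x=x.$ Then $x$ comes from $\Q(\ve).$ The prime of
this field below $u_1$ is generated by $3-\ve,$ so $x=\ve^a(3-\ve)^b.$
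The element $t=\ve-10$ of $\Q(\ve)$ has norm $-23\cdot 43$ and is a uniformizer at
$u_2.$ Define a homomorphism $\delta$ from the local units at $u_2$ to $\F_p$ by
$y\equiv y_0(1+\delta(y)t)$ mod $t^2,$ with $y_0\in\Z.$ The local norm of $3-\ve$
at $u_2$ is $e^2+3e+8\equiv 486,$ and $486^{22}\equiv 1+10\cdot 23$ mod $23^2.$
Hence
$$\begin{pmatrix}\delta(\ve)&\delta(3-\ve)\\ \nu_2(\ve)&\nu_2(3-\ve)\end{pmatrix}
=\begin{pmatrix}1/10&1/7\\-12&10\end{pmatrix}.$$
The determinant is $19/7\ne 0$ in $\F_{23}.$ Since $x$ is a $p$-th power at $u_2,$
it follows that $x=1.$

{\em Proof of (B3).} The local groups $H^2$ in (\ref{PT}) vanish, and so do the
$V_j.$ Thus $H^2(G_\Sigma(N_j),\F_p)=0,$ and $H(N_j)\to H_{u_1}$ is onto.
By the global and local Euler characteristic formulas, \cite{NSW}, these two
spaces have dimensions $3p^j+1$ and $2p^j+1.$ So the kernel has dimension $p^j.$
The kernel of $H(N_j)\to H(E)$ has dimension one, and therefore $A_{u_1}$ is
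infinite.

Let $X_i\subset H(E)$ be the space of characters unramified outside $u_i.$
The spaces $X_2$ and $X_3$ are interchanged by $\iota,$ and they meet trivially by
(B1). Suppose that they are infinite. Let $\gamma$ be a topological generator of
$\Gal(E/N).$ The operator $\gamma-1$ is locally nilpotent on $X_i,$ so the kernel
of $(\gamma-1)^p=\gamma^p-1$ on $X_2\oplus X_3$ has dimension at least $2p.$
The elements of this kernel are restrictions of elements of $H(N_1),$ because
$H^2(\Z_p,\F_p)=0.$ At $u_1$ these characters of $N_1$ become unramified over $E,$
which confines their components there to a space of dimension two.
Thus $2p\leq p+2,$ a contradiction. Hence $X_2$ and $X_3$ are finite.

Finally, let $c$ be a non-constant function on $\{u_2,u_3\}.$ After subtracting a
constant and rescaling, we have $c(u_2)=1$ and $c(u_3)=0.$ If $\eta\in A_{u_1}$
and $m_c(\eta)=0,$ then there is $\psi\in X_2$ with $\eta-\psi\in X_3.$
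So $m_c$ has finite kernel on the infinite space $A_{u_1},$ and its image is
infinite.
\end{proof}

\begin{thebibliography}{HMR2}

\bibitem[Fr]{Frohlich} A. Fr\"ohlich, {\em Central extensions, Galois groups, and
ideal class groups of number fields,} Contemp. Math. {\bf 24}, AMS, 1983.

\bibitem[Go]{Gold} R. Gold, The nontriviality of certain $\Z_l$-extensions,
{\em J. Number Theory} {\bf 6} (1974), 369--373.

\bibitem[HMR1]{HMR2} F. Hajir, C. Maire, R. Ramakrishna, Infinite class field
towers of number fields of prime power discriminant, {\em Adv. Math.} {\bf 373}
(2020), arXiv:1904.07062.

\bibitem[HMR2]{HMR} F. Hajir, C. Maire, R. Ramakrishna, On Ozaki's theorem
realizing prescribed $p$-groups as $p$-class tower groups, {\em Algebra Number
Theory} {\bf 18} (2024), 771--786, arXiv:2204.08408.

\bibitem[HLM1]{HLM1} H. M. Hilden, M. T. Lozano, J. M. Montesinos, The Whitehead
link, the Borromean rings and the knot $9_{46}$ are universal, {\em Collect.
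Math.} {\bf 34} (1983), 19--28.

\bibitem[HLM2]{HLM2} H. M. Hilden, M. T. Lozano, J. M. Montesinos, On knots that
are universal, {\em Topology} {\bf 24} (1985), 499--504.

\bibitem[Ki]{Kim} K.-S. Kim, Maximal unramified $p$-extensions with prescribed
Galois groups: a quantitative refinement of Ozaki's theorem, arXiv:2609.22766.

\bibitem[La]{Lang} S. Lang, {\em Cyclotomic fields I and II,} Springer, 1990.

\bibitem[MS]{MS} C. Maire, K. Sankara, On $S$-split $p$-Hilbert class field towers
with prescribed Galois groups, arXiv:2508.07946.

\bibitem[Mn]{Morin} B. Morin, Utilisation d'une cohomologie \'etale
\'equivariante en topologie arithm\'etique, {\em Compos. Math.} {\bf 144} (2008),
32--60.

\bibitem[Mo]{Morishita} M. Morishita, {\em Knots and primes,} Springer, 2012.

\bibitem[NSW]{NSW} J. Neukirch, A. Schmidt, K. Wingberg, {\em Cohomology of number
fields,} 2nd ed., Springer, 2008.

\bibitem[Oz]{Ozaki} M. Ozaki, Construction of maximal unramified $p$-extensions
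with prescribed Galois groups, {\em Invent. Math.} {\bf 183} (2011), 649--680.

\bibitem[Si]{Sikora} A. S. Sikora, Analogies between group actions on
$3$-manifolds and number fields, {\em Comment. Math. Helv.} {\bf 78} (2003),
832--844; extended version, arXiv:math/0107210.

\bibitem[Th]{Thurston} W. P. Thurston, Universal links, preprint, 1982.

\bibitem[Wi]{Wingberg} K. Wingberg, Galois groups of number fields generated by
torsion points of elliptic curves, {\em Nagoya Math. J.} {\bf 104} (1986), 43--53.

\bibitem[Ya]{Yahagi} O. Yahagi, Construction of number fields with prescribed
$l$-class groups, {\em Tokyo J. Math.} {\bf 1} (1978), 275--283.

\end{thebibliography}

\end{document}
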